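# Isomorphisms between dual towers near a CM point

Claude

*Autonomous unpublished manuscript*

**Résumé.** Tout isomorphisme entre variétés de Shimura locales basiques adjointes en niveau infini, défini seulement au voisinage d'un point CM, provient d'un isomorphisme des données et de la dualité.

**Abstract.** We show that an isomorphism between basic adjoint local Shimura varieties at infinite level, defined only near a CM point, comes from an isomorphism of the data and from duality. Neither equivariance nor compatibility with the base fields is assumed.

## Introduction

This article determines the isomorphisms between basic local Shimura varieties at infinite level, including those defined only near one CM point.

Let $F|\mathbb Q_p$ be finite, let $n\geq2$, and let $D$ be the division algebra of invariant $1/n$ over $F$. Following Faltings [Fal], Fargues [Far] constructs an equivariant bijection
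$$\Theta:\mathcal M^{LT}_\infty\longrightarrow\mathcal M^{Dr}_\infty$$
on points with values in complete valued fields. It amounts to transposing a matrix of crystalline periods. This bijection was upgraded to an isomorphism of formal schemes in [FGL], of adic spaces for basic EL data in [SW13, 7.2.3], and of diamonds for all basic data in [SW20, §23.3].

These are existence theorems. The closest results on uniqueness that we know in the literature are global and concern finite level: the automorphism groups of Drinfeld's space [Be] and of products of such spaces [Al].

By a *datum* we mean a basic local Shimura datum $(G,b,\mu)$ over $\mathbb Q_p$, with $G\neq1$ adjoint and $\mu$ non-trivial on each $\mathbb Q_p$-simple factor. For local questions this is no restriction (§7.1). Let $\mathcal M$ be its infinite-level space over a complete algebraically closed field $C|\mathbb Q_p$. Call an isomorphism between two such spaces *standard* if it is composed of:

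- isomorphisms of the data, which include the action of $G(\mathbb Q_p)\times J_b(\mathbb Q_p)$;
- isomorphisms of the tilted base fields matching the points $\infty$ of the Fargues–Fontaine curves, that is, isomorphisms $C\simeq C'$ and powers of Frobenius;
- duality on some of the simple factors.

**Theorem A.** *Let $\mathcal M$ and $\mathcal M'$ be attached to two data, over fields $C$ and $C'$. Let $U\subset\mathcal M$ be a connected open subspace containing a CM point. Every open immersion of diamonds $f:U\to\mathcal M'$ is the restriction of a unique standard isomorphism $\mathcal M\simeq\mathcal M'$.*

Thus one germ of the tilted space remembers $C$, the datum up to duality, and the two towers. At finite level, by contrast, the germ at a $C$-point is just that of a polydisc. Exceptional and anisotropic groups are allowed. For the towers of [Far] the result reads as follows.

**Theorem B.** *Let $U$ be a connected open subspace of a connected component of $\mathcal M^{LT}_{\infty,C}$, containing a CM point. Every open immersion over $C$ of $U$ into a connected component of $\mathcal M^{Dr}_{\infty,C}$ is the restriction of $\Theta\circ(g,d)$ for some $(g,d)\in\mathrm{GL}_n(F)\times D^\times$.*

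The proof uses the adjoint period matrix $\Psi$, whose entries lie in $t^{-1}B^{\varphi=p}$. This space is both a Banach space and an open disc, and functions with values in it satisfy a Harnack inequality.

A local automorphism $a$ preserves the locus where $\mathcal M$ is not cohomologically smooth. On that locus part of $\Psi$ is rational. Together with Harnack's inequality, this makes the normalized differences $\Psi\circ a-\Psi$ relatively compact as $a$ tends to the identity. Their limits are algebraic vector fields, and a slope argument shows that these come from the group.

The pattern of passing to normalized differences is H. Cartan's, from the theory of bounded domains. The study of the smooth locus is due to Ivanov–Weinstein [IW] and Howe [Ho]. What we need about it is proved in the appendix.

*Prerequisites: the Fargues–Fontaine curve, diamonds, and the existence of the duality isomorphism ([FS], [S2], [SW20]).*

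*Warning: $p$ is arbitrary. Unless we say otherwise, "point" means $C$-point. On a first reading one may take $G$ simple.*

## 1. Functions on profinite coverings

Normalize $v(p)=1$, and put $v(w)=v(w^\sharp)$ on tilts. Our spaces are locally torsors under compact $p$-adic Lie groups over smooth rigid spaces. Their quasi-compact opens come from finite level. Hence such an open is determined by its points, and sup norms can be computed on points.

### 1.1. A two-constants inequality

Let $\mathbb B_\rho=\{v(z_i)\geq\rho\}\subset\mathbb A^d_C$, and let $V\to\mathbb B_0$ be a torsor under a profinite group. For a function $g$ on $V$ and a set $E$ of points of $\mathbb B_0$, let $v(g,E)$ be the infimum of $v(g)$ over the points above $E$.

**Lemma 1.1.** *Let $g$ lie in $\widehat{\mathcal O}^+(V)$ or $\mathcal O^{\flat+}(V)$. For rational $0<\rho\leq\rho'$ and integers $m\geq1$,*
$$v(g,\mathbb B_\rho)\geq\frac{\rho}{\rho'}\,v(g,\mathbb B_{\rho'}),\qquad v(g,\mathbb B_m)\geq\frac m{m+1}\,v(g,p^m\mathbb Z_p^d).$$

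*Proof.* Suppose first that $g\in\mathcal O_C\langle z\rangle$. The function $\rho\mapsto v(g,\mathbb B_\rho)$ is concave and non-negative, which gives the first inequality.

For the second, put $A=v(g,p^m\mathbb Z_p^d)$ and write $g(p^my)=\sum_\nu b_\nu\,\nu!\binom y\nu$. The monomial $y^\kappa$ is an integral combination of the $\nu!\binom y\nu$ with $\nu\leq\kappa$, so $v(b_\nu)\geq m|\nu|$. The Mahler coefficient $\nu!b_\nu$ is an integral combination of values of $g$ on $p^m\mathbb Z^d$, so $v(b_\nu)\geq A-|\nu|$. Hence $(m+1)v(b_\nu)\geq mA$, as required.

In general, passing to $g^\sharp$ reduces us to $\widehat{\mathcal O}^+$. Adjoining the $p$-power roots of the $1+pz_i$ makes $V$ affinoid perfectoid. Then $g$ is a uniform limit of functions in $\mathcal O^+(Y)$, with $Y\to\mathbb B_0$ finite étale [S1, §4]. For such a function, with characteristic polynomial $T^r+a_1T^{r-1}+\dots+a_r$, the least valuation above $z$ is $\min_k v(a_k(z))/k$. Apply the first case to the $a_k$ and pass to the limit. ∎

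The lemma also holds with any other centre.

### 1.2. Analytic continuation

Fix a prime $\ell\neq p$. A point is *singular* if it has no open neighbourhood which is $\ell$-cohomologically smooth over $C^\flat$.

**Proposition 1.2.** *Let $\mathcal N$ be a torsor under a $p$-adic Lie group over an open subspace of a smooth projective variety. Suppose that its non-singular points are dense.*

1. *Every quasi-compact open of $\mathcal N$ has finitely many connected components.*
2. *A section of $\widehat{\mathcal O}$ or $\mathcal O^\flat$ on a connected open is zero if it vanishes on a non-empty open.*

*Proof.* (1) Such an open $V$ is stable under a compact open subgroup $K$, and we may assume $V/K$ connected. Then $K$ is transitive on $\pi_0(V)$. Choose a non-empty, $K$-stable, quasi-compact and cohomologically smooth open $V'\subset V$. The group $H^0(V',\mathbb F_\ell)$ is finite [S2, 23.12], and every component of $V$ meets $V'$.

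(2) It suffices to treat $\widehat{\mathcal O}$. By (1), we may work on a connected $V$ which is a $K$-torsor over an affinoid $\operatorname{Spa}A$ with a toric chart. Shrinking $K$, we may assume that our function $g$ vanishes above a non-empty rational subset $\operatorname{Spa}A'$. The map $A\to A'$ is injective.

The perfectoid toric cover $A_\infty$ is a completed direct sum of copies of $A$. Above it, $V$ has as its ring $R$ the completed union of a tower of finite étale $A_\infty$-algebras $R_i$. By almost purity there are $b_i\in R_{i+1}$ of trace $1$ in $R_i$, with $v(b_i)\geq-2^{-i}$. Composing the maps $\operatorname{tr}(b_i\,\cdot)$ gives uniformly bounded $A_\infty$-linear projections $R\to R_i$, which converge pointwise to the identity.

It follows that the bounded $A$-linear forms $\lambda:R\to A$ separate the elements of $R$. Since $g$ is zero in $R\widehat\otimes_AA'$, each $\lambda(g)$ is zero in $A'$, hence in $A$. ∎

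### 1.3. The disc of periods

Let $X$ be the Fargues–Fontaine curve of $C^\flat$, let $\mathcal K$ be its function field, and let $\infty=\{t=0\}$. Put $\mathbb D(S)=H^0(X_S,\mathcal O(\infty))$.

The map $w\mapsto t^{-1}\log[1+w]$ identifies the perfectoid open unit disc over $C^\flat$ with $\mathbb D$ [FS, II.2.2]. For $u\in\mathbb D(C)$ with coordinate $w(u)$, set
$$\|u\|=1/v(w(u)).$$
Then $\|u-u'\|=1/v(w(u)-w(u'))$, and $\|pu\|=\|u\|/p$ because $w(pu)=w(u)^p$. This is an ultrametric $\mathbb Q_p$-norm defining the usual Banach topology.

## 2. Notation concerning basic local Shimura varieties

### 2.1. The matrix $\Psi$

Since $G$ is adjoint and $b$ is basic, the bundle $\mathcal E_b$ is the pullback of a $G$-torsor $I$ over $\mathbb Q_p$ [Ko]. Put $J=\operatorname{Aut}_G(I)=J_b$ and $H=G\times J$, and write $\mathfrak h=\mathfrak g\times\mathfrak j$ for the Lie algebras. An isomorphism of data means an isomorphism of triples $(G,I,\mu)$.

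The space $\mathcal M$ classifies the sections $\phi$ of $I$ over $X_S\setminus\infty$ which are meromorphic of relative position $\mu$ along $\infty$. It is the product of the spaces $\mathcal M_i$ of the simple factors. The group $H(\mathbb Q_p)$ acts by $\phi\mapsto j\phi g^{-1}$. The orbit of a point under an open subgroup is Zariski dense in $I_{\mathcal K}$. In particular only $1\in H(\mathbb Q_p)$ acts trivially on a non-empty open.

The dual datum is $(J,I^{\mathrm{op}},\mu^{-1})$, and duality is $\phi\mapsto\phi^{-1}$. By [SW20, §23.3], the Hodge–Tate map $\pi:\mathcal M\to\mathcal F$ is a $G(\mathbb Q_p)$-equivariant $J(\mathbb Q_p)$-torsor over an open subspace of a flag variety $\mathcal F$ of $G_C$. Put $d=\dim\mathcal F$.

The adjoint action identifies $I$ with a component of the variety of Lie algebra isomorphisms $\mathfrak g\to\mathfrak j$. This component is closed in $\operatorname{Hom}(\mathfrak g,\mathfrak j)$. As $\mu$ is minuscule, we obtain a monomorphism
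$$\Psi=\operatorname{Ad}\phi:\mathcal M\longrightarrow\operatorname{Hom}(\mathfrak g,\mathfrak j)\otimes\mathbb D.$$
Duality replaces $\Psi$ by its inverse, which is its transpose for the Killing forms.

### 2.2. Special points

Let $x$ be a point. The residue of $\Psi(x)$ at $\infty$ is a linear map $\mathfrak g\to\mathfrak j\otimes C$, with kernel
$$\mathfrak g_x=\{s\in\mathfrak g:\Psi(x)s\in\mathfrak j\}.$$
For small $s\in\mathfrak g_x$, the element $\exp(s,\Psi(x)s)$ fixes $x$.

**Definition 2.1.** The point $x$ is *non-special* if $\mathfrak g_x=0$. It is *CM* if $\mathfrak g_x$ contains a regular semisimple element.

Every point coming from a maximal torus is CM.

Let $\mathbb V\subset\operatorname{Hom}(\mathfrak g,\mathfrak j)\otimes\mathcal O_X(\infty)$ be the bundle of sections whose residue kills the simple factors of $\mathfrak g_C$ on which $\mu$ is trivial. Each $\Psi(x)$ is a section of $\mathbb V$. Consider the map
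$$\mathfrak h\otimes\mathcal O_X\to\mathbb V,\qquad\eta=(s,s')\mapsto\eta\Psi(x)=\operatorname{ad}(s')\Psi(x)-\Psi(x)\operatorname{ad}(s).$$
Let $\mathfrak s_x$ be its kernel and $T_x$ its image. Generically $\mathfrak s_x$ is the graph of $\Psi(x)$, so it is Lagrangian for the difference of the Killing forms.

**Lemma 2.2** (cf. [Ho, §2]). *Non-special points are dense. If $x$ is non-special, all slopes of $T_x$ are positive.*

*Proof.* The Lie algebra $\mathfrak g$ injects into the vector fields on any closed polydisc which is open in $\mathcal F$. Its unit sphere is compact, so there is a point of the polydisc where all these fields attain their Gauss norms. The points above it are non-special.

The bundle $T_x$ is a quotient of a trivial bundle, so its slopes are non-negative. A slope zero would give a non-zero linear form on $\mathfrak h$ killing $\mathfrak s_x$. Since $\mathfrak s_x$ is Lagrangian, this would give a non-zero element of $\mathfrak g_x$. ∎

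The next statement is proved in the appendix.

**Proposition 2.3.**

1. *$T_x$ is a subbundle of $\mathbb V$.*
2. *Non-special points are non-singular.*
3. *CM points are singular.*

In particular Proposition 1.2 applies to $\mathcal M$.

### 2.3. Charts

A *chart* is a connected open $U\subset\mathcal M$, stable under a compact open subgroup $H_0=G_0\times K$ with $K$ pro-$p$, such that $\pi$ makes $U$ a $K$-torsor over an open polydisc $B\subset\mathcal F$. We may always shrink $G_0$.

Every point $x$ has a basis of neighbourhoods consisting of charts. Indeed, $\mathcal M/K\to\mathcal F$ is étale. Take a small closed polydisc in $\mathcal M/K$ centred at the image of $x$, and the open polydisc inside it. The preimages of both are stable under a small $G_0$. Let $U$ be the component of $x$ in the second preimage. It is open by Proposition 1.2, so its stabilizer is open, and we shrink $K$ and $G_0$ accordingly.

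## 3. Harnack's inequality and a compactness criterion

Fix a chart $U\to B$.

**Proposition 3.1.** *The sup norms on $\mathbb D(U)$ over the non-empty, quasi-compact, $K$-stable opens of $U$ are all equivalent. They make $\mathbb D(U)$ a Banach space.*

*Proof.* In suitable coordinates, the images of two such opens lie in $\mathbb B_\rho\subset\mathbb B_0\subset B$ with $\rho>0$, and the first contains some $\mathbb B_{\rho'}$. For $u\in\mathbb D(U)$ the function $w(u)$ is bounded by $1$. So Lemma 1.1 bounds the norm above $\mathbb B_\rho$ by $\rho'/\rho$ times the norm above $\mathbb B_{\rho'}$. A Cauchy sequence therefore converges on every quasi-compact open. ∎

Write $\|u\|$ for one of these norms. Let $y$ be a point of $U$. Choose $e_1,\dots,e_d\in\mathfrak g$ giving a basis of the tangent space of $\mathcal F$ at $\pi(y)$, and put $\gamma(z)=\exp(\sum z_ke_k)$. After scaling the $e_k$ we may assume that:

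- $z\mapsto\gamma(z)\pi(y)$ is an open immersion $\mathbb B_0\to B$;
- $\gamma(z)\in G_0$ and $\|\operatorname{Ad}\gamma(z)-1\|\leq|z|$ for $z\in\mathbb Z_p^d$.

The set of points above $p^m\mathbb Z_p^d$ is then
$$\Sigma_m(y)=K\gamma(p^m\mathbb Z_p^d)\,y\subset H_0y.$$
The two inequalities of Lemma 1.1, together with Proposition 3.1, give a constant $c_y$ such that
$$\|u\|\leq c_y(m+1)\sup_{\Sigma_m(y)}\|u\|\qquad(u\in\mathbb D(U),\ m\geq1).\tag{1}$$

**Proposition 3.2.** *Let $(u_n)$ be a bounded sequence in $\mathbb D(U)$, let $\Lambda\subset\mathbb D(C)$ be a finite-dimensional subspace, and let $c>0$. Suppose that for each $m$ and all large $n$, the values of $u_n$ on $\Sigma_m(y)$ lie within $cp^{-m}$ of $\Lambda$. Then $(u_n)$ has a convergent subsequence.*

*Proof.* We may take $c$ rational. Fix $m$, put $\varepsilon=cp^{-m}$, and let $\mathbb D_\varepsilon$ be the ball of radius $\varepsilon$. There is a lattice $\Lambda_0\subset\Lambda$ such that, for large $n$, the function $u_n$ sends $\Sigma_m(y)$ into the group $\Gamma=\Lambda_0+\mathbb D_\varepsilon$.

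Let $\lambda_1=0,\dots,\lambda_r$ represent the finite group $\Gamma/\mathbb D_\varepsilon$, and put
$$P(u)=\prod_a\bigl(w(u)-w(\lambda_a)\bigr),\qquad\text{so that}\quad v(P(u))=\sum_a\|u-\lambda_a\|^{-1}.$$
Translation permutes the cosets, so the ultrametric inequality gives
$$v(P(u))\geq A:=\sum_a\max(\varepsilon,\|\lambda_a\|)^{-1}\quad\text{if }u\in\Gamma,$$
$$v(P(u))\leq A':=\sum_a\max(2\varepsilon,\|\lambda_a\|)^{-1}\quad\text{if }u\notin\Lambda_0+\mathbb D_{2\varepsilon}.$$
Since $A'<A$, we can choose $k\geq m$ with $\frac k{k+1}A>A'$. Let $N\subset U$ be the preimage of $p^m\mathbb Z_p^d+\mathbb B_k$. It is a quasi-compact open independent of $n$. Apply Lemma 1.1 to $P\circ u_n$, with the integer $k$ and each centre in $p^m\mathbb Z_p^d$. We find that $u_n$ sends $N$ into $\Lambda_0+\mathbb D_{2\varepsilon}$, a finite disjoint union of discs.

Each of the finitely many components of $N$ goes into a single disc. Along a subsequence these discs do not depend on $n$. For that subsequence, (1) gives
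$$\|u_n-u_{n'}\|\leq2cc_y(m+1)p^{-m}.$$
The bound tends to $0$ as $m\to\infty$, so a diagonal subsequence is Cauchy. ∎

## 4. Description of the finite functions

### 4.1. Finite functions are algebraic

Keep the chart $U$. Put $\mathcal R=\varinjlim H^0(X_U,\mathcal O(\mathfrak d))$, where $\mathfrak d$ runs over the divisors of $X$. We regard its elements as functions $U(C)\to\mathcal K$.

Call $u\in\mathcal R$ *finite* if its $H_0$-translates span a finite-dimensional $\mathbb Q_p$-space. The finite functions form a $\mathcal K$-algebra $\mathcal A$. It contains the entries of $\Psi$, hence the coordinate ring $\mathcal K[I]$.

**Lemma 4.1.** *Let $u\in\mathcal R$. If $u$ vanishes on an orbit of an open subgroup of $H_0$, it is zero. If $u$ is invariant under an open subgroup of $K$, it is constant.*

*Proof.* Let $u$ be a section of $\mathcal O(\mathfrak d)$, and let $u_\infty\in\widehat{\mathcal O}(U)$ be its restriction to $\infty$.

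In the first case, $u_\infty$ vanishes on a set $\Sigma_1(y)$ of a smaller chart. By Lemma 1.1 it vanishes on an open set.

In the second case, subtract a constant so that $u$ vanishes at a point $y$. Near $y$ it descends to a polydisc, and $u_\infty$ becomes a rigid function which lifts to $\mathbb B^+_{dR}/t^2$. The obstruction to such a lift is the differential, by the Poincaré lemma of [S1, §6]. So $u_\infty$ vanishes near $y$.

In both cases $u_\infty=0$ by Proposition 1.2, and $u$ is a section of $\mathcal O(\mathfrak d-\infty)$. Repeat until the degree is negative. ∎

**Proposition 4.2.** *The scheme $I_1=\operatorname{Spec}\mathcal A$ is a homogeneous variety under $H^{sc}_{\mathcal K}$, finite over $I_{\mathcal K}$. Each point $x$ of $U$ defines a $\mathcal K$-point of $I_1$, whose infinitesimal stabilizer is $\mathfrak s_x\otimes\mathcal K$. With this origin, $I_1$ is a group isogenous to $G_{\mathcal K}$, on which $\mathfrak h$ acts by left and right translations.*

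*Proof.* A continuous finite-dimensional representation of $H_0$ agrees near $1$ with an algebraic representation of $H^{sc}$. Thus $H^{sc}$ acts on $\mathcal A$. Sending $u$ to the germ of $h\mapsto u(hx)$ gives an equivariant homomorphism $\mathcal A\to\mathcal K[H^{sc}]$, which is injective by Lemma 4.1.

Let $Z$ be the centre of $J^{sc}$. Let $E\subset\mathcal A^Z$ be a finite-dimensional $J$-stable $\mathbb Q_p$-subspace, and let $\iota(y)\in E^*\otimes\mathcal K$ be evaluation at $y$. Put $j(y)=\phi_y\phi_x^{-1}\in J(\mathcal K)$. The function $j(y)^{-1}\iota(y)$ is invariant under an open subgroup of $K$, hence constant. Therefore $E\subset\mathcal K[I]$. So $\mathcal A^Z=\mathcal K[I]$, and $\mathcal A$ is integral over this ring.

Let $\Delta\subset H^{sc}_{\mathcal K}$ be the graph of the isomorphism defined by $\Psi(x)$. Right translation by $\Delta$ fixes $\mathcal K[I]$. Since $\Delta$ is connected, it also fixes every element integral over that ring. Hence
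$$\mathcal K[I]\subset\mathcal A\subset\mathcal K[H^{sc}/\Delta]\simeq\mathcal K[G^{sc}].$$
So $I_1$ is a homogeneous variety between $G^{sc}_{\mathcal K}$ and $G_{\mathcal K}$, which proves the assertions. ∎

### 4.2. Functions with bounded poles

Let $\mathcal A_{\mathfrak d}\subset\mathcal A$ consist of the functions all of whose values lie in $H^0(X,\mathcal O(\mathfrak d))$. It is stable under $\mathfrak h$. The next proof is the usual slope method (cf. [Bo]).

**Lemma 4.3.** *The $\mathcal K$-span of $\mathcal A_{\mathfrak d}$ is finite-dimensional.*

*Proof.* Let $x$ be non-special, and let $\epsilon>0$ be the least slope of $T_x$. Take $u_1,\dots,u_r\in\mathcal A_{\mathfrak d}$ independent over $\mathcal K$. Filter the trivial bundle $\mathcal E=\bigoplus\mathcal O_Xu_k$ by subbundles $\mathcal E^N$, according to the order of vanishing at $x\in I_1(\mathcal K)$.

The formula $u\mapsto\bigl((\eta_1,\dots,\eta_N)\mapsto(\eta_1\cdots\eta_Nu)(x)\bigr)$ gives an injection
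$$\mathcal E^N/\mathcal E^{N+1}\hookrightarrow(T_x^\vee)^{\otimes N}(\mathfrak d).$$
If $r_N$ is the rank of the left side, then $r_N\leq(\dim G)^N$ and
$$0=\deg\mathcal E\leq\sum_Nr_N(\deg\mathfrak d-N\epsilon).$$
These inequalities bound $r=\sum r_N$ in terms of $\mathfrak d$. ∎

### 4.3. Vector fields

The following lemma is a form of É. Cartan's computation of the isometries of a semisimple group.

**Lemma 4.4.** *Let $G_1$ be a semisimple group in characteristic $0$. Let $L$ be a connected linear algebraic group acting faithfully on the variety $G_1$ and containing the left and right translations. Then $\operatorname{Lie}L=\mathfrak g_1\times\mathfrak g_1$.*

*Proof.* We may work over $\mathbb C$. The orbits of a connected commutative normal subgroup of $L$ are permuted by translations. So they are the cosets of a connected normal subgroup of $G_1$. This subgroup is semisimple, and as a variety it is the product of a torus and an affine space. It is therefore trivial, since otherwise its $\pi_3$ would be non-zero. Hence $L$ is semisimple.

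The stabilizer $L_1$ of $1$ is reductive because $G_1$ is affine [Ma]. The Killing form of $L$ therefore induces a non-degenerate $L$-invariant holomorphic metric on $G_1$. This metric is bi-invariant, so its curvature operators are $-\frac14\operatorname{ad}[s,s']$. They span $\operatorname{ad}\mathfrak g_1$.

Now $\operatorname{Lie}L_1$ acts faithfully on the tangent space $\mathfrak g_1$, and it contains and normalizes $\operatorname{ad}\mathfrak g_1$. An element centralizing $\operatorname{ad}\mathfrak g_1$ is scalar on each simple factor and skew-symmetric, hence zero. So $\operatorname{Lie}L_1=\operatorname{ad}\mathfrak g_1$, and $\dim L=2\dim G_1$. ∎

**Proposition 4.5.** *Let $\xi\in\operatorname{Hom}(\mathfrak g,\mathfrak j)\otimes\mathcal A$ satisfy $\xi(x)\in H^0(X,T_x)$ for every point $x$ of $U$. Then $\xi=\eta\Psi$ for some $\eta\in\mathfrak h$.*

*Proof.* The matrix $\xi\Psi^{-1}$ has entries in $\mathcal A$ and values in $\operatorname{ad}\mathfrak j_{\mathcal K}$. So $\xi$ defines a vector field $\partial$ on $I_1$ with $\partial\Psi=\xi$.

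If $u\in\mathcal A_{\mathfrak d}$, its differential at $x$ is a morphism $T_x\to\mathcal O(\mathfrak d)$, and $(\partial u)(x)$ is the image of $\xi(x)$. Thus $\partial$ preserves $\mathcal A_{\mathfrak d}$.

For large $\mathfrak d$, the finite-dimensional space $\mathcal K\mathcal A_{\mathfrak d}$ generates $\mathcal A$. The automorphisms of $\mathcal A$ preserving this space form a linear algebraic group, whose Lie algebra contains $\partial$ and $\mathfrak h_{\mathcal K}$. By Lemma 4.4, $\xi=\eta\Psi$ with $\eta\in\mathfrak h_{\mathcal K}$.

Suppose that $\eta$ has a pole at $z\in X$. Its leading coefficient then lies in the fibre $\mathfrak s_x(z)$ for every $x$. The intersection of these fibres is $H_0$-stable, so it is an ideal of $\mathfrak h\otimes k(z)$. It is also isotropic, hence zero. So $\eta$ has no pole, and $\eta\in\mathfrak h$. ∎

## 5. Isomorphisms close to the identity

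Let $x=(x_i)$ be a point such that each $x_i$ is singular in $\mathcal M_i$. By Proposition 2.3, any CM point will do. Let $U$ be a chart around $x$, and let $U_1\subset U$ be an $H_0$-stable quasi-compact open containing $x$. We use the sup norm on $U_1$.

**Theorem 5.1.** *Let $a_n:U\to\mathcal M$ be open immersions over $C^\flat$, with $a_n(U_1)\subset U_1$ and $\|\Psi\circ a_n-\Psi\|\to0$. For large $n$, the map $a_n$ is the restriction of an element of $H_0$, and these elements tend to $1$.*

*Proof.* **First step: normalization.** Choose $h_n\in H_0$ minimizing
$$\delta_n=\|\Psi\circ h_na_n-\Psi\|.$$
A limit point of $(h_n)$ acts trivially on $U_1$, so $h_n\to1$. If $\delta_n=0$, then $a_n=h_n^{-1}$.

Suppose therefore, after passing to a subsequence, that all $\delta_n$ are positive. Replace $a_n$ by $h_na_n$. Choose $\lambda_n\in p^{\mathbb Z}$ with $\delta_n\leq|\lambda_n|<p\delta_n$, and put
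$$\xi_n=\lambda_n^{-1}(\Psi\circ a_n-\Psi)\ \in\ \mathcal B:=\operatorname{Hom}(\mathfrak g,\mathfrak j)\otimes\mathbb D(U).$$

**Second step: choice of singular orbits.** Fix a simple factor $i$. Consider the singular points of $U_1$ whose components other than the $i$-th are non-special.

Such points exist: keep $x_i$, and move the other components of $x$ to nearby non-special points. The result is singular because cohomological smoothness descends along a smooth surjective projection [S2, 23.13].

Among these points choose $y^{(i)}$ with $\dim\mathfrak g_{y^{(i)}}$ minimal. By Proposition 2.3 we have $0\neq\mathfrak g_{y^{(i)}}\subset\mathfrak g_i$.

Put $\Sigma=\bigcup_iH_0y^{(i)}$, a compact set of points. The $\mathfrak g_y$ for $y\in\Sigma$ span an ideal meeting every simple factor, so they span $\mathfrak g$. Let $\Lambda\subset\mathbb D(C)$ be spanned by $1$ and the entries of the $\Psi(y)$ for $y\in\Sigma$. It is finite-dimensional. For $\xi\in\mathcal B$ put
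$$e(\xi)=\sup\{\operatorname{dist}(\xi(y)s,\ \mathfrak j\otimes\Lambda):y\in\Sigma,\ s\in\mathfrak g_y,\ |s|\leq1\}.$$

**Third step: $e(\xi_n)\to0$.** Let $y\in H_0y^{(i)}$. The point $a_n(y)\in U_1$ is singular, since $a_n$ is an open immersion. The residue of $\Psi(a_ny)$ tends to that of $\Psi(y)$, uniformly in $y$. So for large $n$ the components of $a_n(y)$ other than the $i$-th are non-special.

Minimality gives $\dim\mathfrak g_{a_ny}\geq\dim\mathfrak g_y$. A limit of kernels is contained in the kernel of the limit. Hence $\mathfrak g_{a_ny}\to\mathfrak g_y$ in the Grassmannian, uniformly in $y$ by compactness.

Given $s$ in the unit ball of $\mathfrak g_y$, we can therefore choose $s_n\in\mathfrak g_{a_ny}$ with $|s_n-s|\to0$ uniformly. Since $\Psi(a_ny)s_n\in\mathfrak j$,
$$\xi_n(y)s_n=\lambda_n^{-1}\bigl(\Psi(a_ny)s_n-\Psi(y)s_n\bigr)\in\mathfrak j\otimes\Lambda.$$
As $\|\xi_n\|\leq1$, the claim follows.

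**Fourth step: compactness.** We show that any bounded sequence $(\zeta_n)$ in $\mathcal B$ with $e(\zeta_n)\to0$ has a convergent subsequence.

Fix $y\in\Sigma$ and $s\in\mathfrak g_y$. At a point $y'=k\gamma(z)y$ of $\Sigma_m(y)$, the vector $\operatorname{Ad}\gamma(z)s$ lies in $\mathfrak g_{y'}$ and is within $p^{-m}|s|$ of $s$. So the coordinates of $\zeta_ns$ satisfy the hypothesis of Proposition 3.2. Finitely many such vectors $s$ span $\mathfrak g$, which proves the claim.

This has two consequences. First, we may assume that $\xi_n$ converges to some $\xi$ in $W=\{\zeta\in\mathcal B:e(\zeta)=0\}$. Second, the unit ball of the closed subspace $W$ is compact, so $W$ is finite-dimensional. Since $W$ is stable under $\zeta\mapsto h^{-1}\cdot(\zeta\circ h)$ for $h\in H_0$, the entries of $\xi$ are finite functions.

**Fifth step: conclusion.** Let $y$ be any point of $U$. Each $\xi_n(y)$ is a section of $\mathbb V$, hence so is $\xi(y)$. Both $\Psi(y)$ and $\Psi(a_ny)$ preserve brackets, so in the limit
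$$\xi[s,s']=[\xi s,\Psi s']+[\Psi s,\xi s'].$$
Thus $\xi(y)\Psi(y)^{-1}$ is a derivation of $\mathfrak j_{\mathcal K}$, necessarily inner. So $\xi(y)$ lies generically in $T_y$, and Proposition 2.3(1) gives $\xi(y)\in H^0(X,T_y)$.

By Proposition 4.5, $\xi=\eta\Psi$ with $\eta\in\mathfrak h$. Then
$$\Psi\circ\exp(-\lambda_n\eta)a_n-\Psi=\lambda_n(\xi_n-\xi)+O(|\lambda_n|^2)$$
has norm $o(\delta_n)$. This contradicts the minimality of $\delta_n$. ∎

## 6. Extension of isomorphisms

### 6.1. The base field is intrinsic

**Proposition 6.1.** *Let $U\subset\mathcal M$ be a connected open, and let $C_1$ be an algebraically closed perfectoid field of characteristic $p$. Every morphism $U\to\operatorname{Spa}C_1$ factors through $\operatorname{Spa}C^\flat$.*

*Proof.* We must show that the pullback $w$ of any pseudo-uniformizer of $C_1$ is constant. By Proposition 1.2 we may assume that $U\to B$ is a chart.

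Let $Y$ be a connected component of the preimage of a one-dimensional closed disc in $B$. Suppose that $w(y_1)\neq w(y_2)$ for two points of $Y$. For a suitable large integer $r$, the function $g=w^{-r}-w(y_1)^{-r}$ satisfies $g(y_1)=0$ and $|g(y_2)|>1$.

By connectedness, some rank one point of $Y$ maps under $g$ to the Gauss point of the unit disc. There the reduction $\bar g$ is transcendental over the residue field $k$ of $C$. The point below it in the disc is thus of type 2, with residue field $k(T)$. The reductions of all functions at our point lie in a normal extension $\kappa|k(T)$ whose automorphism group is a subquotient of $K$.

For each $\lambda\in\overline{\mathbb F}_p$, the equation $z^p-z=\lambda g$ is solvable on $U$: subtract a solution in $C^\flat$ for the constant term from a solution pulled back from $C_1$. So $\kappa$ contains the roots of all the equations $z^p-z=\lambda\bar g$. These generate an infinite elementary abelian $p$-extension of $k(\bar g)$, and hence of its finite extension $k(T,\bar g)$. This is impossible, since closed subgroups of $K$ are topologically finitely generated.

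So $w$ is constant on each such $Y$. Using the discs through the image of a fixed point $x$, we get $w(U(C))=w(Kx)$. This set is compact, so it is covered by finitely many disjoint discs of any given radius. As $U$ is connected, $w$ is constant. ∎

### 6.2. Proof of Theorem A

Apply Proposition 6.1 to $f$ and to its inverse on $f(U)$. We may then identify $C'^\flat$ with $C^\flat$ so that $f$ is a morphism over $C^\flat$. The two spaces now involve the same curve $X$, with points $\infty$ and $\infty'$ which may differ.

**Equivariance.** Choose a connected quasi-compact open $V\subset U$ containing the CM point, and inside it a chart and an open $U_1$ as in §5. A small compact open subgroup $H_0'\subset H'(\mathbb Q_p)$ preserves $f(V)$ and $f(U_1)$. By continuity of the action, $\Psi\circ f^{-1}hf\to\Psi$ uniformly on $V$ as $h\to1$.

By Theorem 5.1, after shrinking $H_0'$, each $f^{-1}hf$ agrees on the chart with an element $\beta(h)\in H(\mathbb Q_p)$. By Proposition 1.2 they agree on $V$. The map $\beta$ is an injective continuous homomorphism. It is therefore analytic, with injective derivative $\alpha:\mathfrak h'\to\mathfrak h$.

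**Comparison of the period matrices.** The entries of $\Psi\circ f^{-1}$ are finite functions on any chart of $\mathcal M'$ contained in $f(V)$. They generate a copy of $\mathcal K[I]$. Proposition 4.2 for $\mathcal M'$ gives
$$\dim G\leq\dim G',\qquad\alpha(\mathfrak s'_{f(y)})\subset\mathfrak s_y\quad\text{for every point $y$ of $V$}.$$
Since $\alpha$ is injective, it is an isomorphism, and the inclusions are equalities.

Two distinct simple ideals of $\mathfrak h$ form a pair $\{\mathfrak g_i,\mathfrak j_i\}$ exactly when $\mathfrak s_y$ does not project generically onto their sum. So $\alpha$ respects these pairs. After dualizing some factors of the second datum, we have $\alpha=(\alpha_G,\alpha_J)$ and
$$\alpha_J\circ\Psi'(f(y))=\Psi(y)\circ\alpha_G.\tag{2}$$

**Conclusion.** The map $\alpha_G$ integrates to an isomorphism of adjoint groups. By (2), $\alpha$ matches the components $I'$ and $I$ of the two varieties of isomorphisms. The only pole of $\Psi(y)$ is $\infty$, and that of $\Psi'(f(y))$ is $\infty'$. So $\infty=\infty'$, and comparing relative positions matches $\mu'$ with $\mu$.

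We obtain a standard isomorphism which agrees with $f$ on $V$, hence on $U$ by Proposition 1.2. It is unique, because $f$ determines both the identification of the tilted fields and $\alpha$. ∎

**Remark 6.2.** The proof only needs a point of $U$ which is singular in each simple factor. We make no assertion about the other germs.

**Remark 6.3.** The hypothesis that $b$ is basic cannot be dropped. For $\mathrm{GL}_2$ and $\mathcal E_b=\mathcal O\oplus\mathcal O(1)$, the components are perfectoid open discs, and they have many more automorphisms.

## 7. Return to the two towers

### 7.1. Connected components and arbitrary groups

The Grothendieck–Messing period map makes $\mathcal M$ a $G(\mathbb Q_p)$-torsor over the admissible locus, which is connected [GL, Theorem 1.1]. So $G(\mathbb Q_p)$ permutes the components of $\mathcal M$ transitively.

Every component contains a CM point. Indeed, choose an anisotropic maximal torus $T\subset G$ [PR, Theorem 6.21], and modify the trivial $T$-bundle by a cocharacter in the class $\mu$. The resulting $G$-bundle has Newton point $0$ and the same Kottwitz invariant as $\mathcal E_b$, so it is isomorphic to $\mathcal E_b$. This gives a point $x$ with $\operatorname{Lie}T\subset\mathfrak g_x$. Theorem A now yields the global statement.

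**Corollary 7.1.** *Every isomorphism of diamonds between connected components of $\mathcal M$ and $\mathcal M'$ is standard. The group of $C$-automorphisms of a component is an open subgroup of $\operatorname{Aut}(\mathfrak g\times\mathfrak j)$.*

Now let $\mathcal N$ be the infinite-level space over $C$ of any basic local Shimura datum $(\widetilde G,b,\mu)$ with $\mu$ non-central. By Weil restriction we may work over $\mathbb Q_p$. Let $G$ be the product of the simple factors of $\widetilde G^{ad}$ on which $\mu$ is non-trivial. Let $G_1\subset\widetilde G$ be the corresponding semisimple normal subgroup.

The space attached to $\widetilde G/G_1$ is a locally profinite set. The non-empty fibres of $\mathcal N$ over it are $G_1(\mathbb Q_p)$-torsors over the admissible locus. The map $G_1(\mathbb Q_p)\to G(\mathbb Q_p)$ has finite kernel and open image, so these fibres are finite étale over unions of components of $\mathcal M$.

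Proposition 1.2 therefore applies to these fibres, and near each point a component of $\mathcal N$ is isomorphic to $\mathcal M$. So Theorem A classifies the germs at CM points, with their isomorphisms, for the components of all basic local Shimura varieties of positive dimension.

### 7.2. Proof of Theorem B

Let $f$ be the given immersion followed by $\Theta^{-1}$. The space $\mathcal M^{LT}_{\infty,C}$ is an $F^\times$-torsor over the space $\mathcal M$ of $G=\operatorname{Res}_{F|\mathbb Q_p}\mathrm{PGL}_n$, for which $J(\mathbb Q_p)=D^\times/F^\times$. By §7.1 and Theorem A, near the CM point $f$ lies over a standard $C$-automorphism of $\mathcal M$.

This automorphism involves no duality, because $\mathfrak g$ has non-zero nilpotent elements and $\mathfrak j$ has none. The induced automorphism of $G$ preserves $\mu$. Since $\mu$ is supported at one embedding of $F$, that automorphism is $F$-linear. It is inner, because for $n\geq3$ the diagram automorphism moves $\mu$.

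After composing with an element of $\mathrm{GL}_n(F)$, we are left with an automorphism of the torsor $I$. This comes from $D^\times$. We may thus assume that $\Psi\circ f=\Psi$ near the CM point, hence on $U$ by Proposition 1.2.

It follows that $f(y)=z(y)y$ for a continuous map $z:|U|\to F^\times$. As $U$ is connected, $z$ is constant. ∎

## Appendix A. Smooth and singular points

We prove Proposition 2.3. Part (2) is due to Ivanov–Weinstein [IW] for EL data, and it is a case of the conjecture of [Ho]. We follow their method. Part (3) appears in [IW] for the modular curve. Our argument for it is a local Lefschetz computation in the spirit of [HKW].

### A.1. Parts (1) and (2)

We use the Jacobian criterion [FS, IV.4.2]. It states that if $Z\to X$ is smooth and quasi-projective, then its space of sections is cohomologically smooth on the open locus of sections $\sigma$ for which $\sigma^*T_{Z/X}$ has positive slopes.

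Let $\overline Z$ be the closure of $I\times(X\setminus\infty)$ in the total space of $\mathbb V$. Over $B^+_{dR}$, choose a trivialization of $I$ and a representative of $\mu$ such that $\phi_x=\mu(t)$. Then $\overline Z$ becomes a product over the absolutely simple factors of $G$. A factor on which $\mu$ is trivial contributes the group itself.

For any other factor, write $\mathfrak n^-\oplus\mathfrak m\oplus\mathfrak n^+$ for the weight decomposition under $\mu$, and consider
$$\mathfrak n^+\times M\times\mathfrak n^-\longrightarrow\operatorname{End}(\mathfrak n^-\oplus\mathfrak m\oplus\mathfrak n^+),\qquad(a,m,a')\mapsto t\operatorname{Ad}\bigl(e^am\,\mu(t)\,e^{a'}\bigr).$$
Since $t\operatorname{Ad}\mu(t)=\operatorname{diag}(1,t,t^2)$, the blocks $\mathfrak n^-\to\mathfrak n^-$, $\mathfrak n^-\to\mathfrak m$ and $\mathfrak m\to\mathfrak n^-$ are respectively
$$\operatorname{Ad}m,\qquad\operatorname{ad}a\circ\operatorname{Ad}m,\qquad\operatorname{Ad}m\circ\operatorname{ad}a'.$$
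The factor is simple and adjoint, so $M$ acts faithfully on $\mathfrak n^-$. Hence our map is a closed immersion into the open set where the first block is invertible. Its image is flat and is generically the big cell, so it equals the intersection of $\overline Z$ with that open set.

Remove from the fibre of $\overline Z$ at $\infty$ the locus where one of the first blocks is not invertible. We obtain a smooth quasi-projective $Z\to X$. By the description above, its sections have relative position $\mu$, and they form an open neighbourhood of $x$ in $\mathcal M$.

The same description shows that $\mathfrak h\otimes\mathcal O_X\to x^*T_{Z/X}$ is surjective. So $T_x=x^*T_{Z/X}$ is a subbundle of $\mathbb V$, which is (1). Lemma 2.2 and the Jacobian criterion give (2). ∎

### A.2. Part (3)

The construction of charts uses only part (2). Let $s\in\mathfrak g_x$ be regular semisimple, and suppose that $x$ is non-singular. Choose a cohomologically smooth chart $U\to B$ around $x$ such that $\pi(x)$ is the only zero of $s$ in $B$.

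For large $N$, the element $(\tau,\tau')=\exp p^N(s,\Psi(x)s)$ lies in $H_0$ and fixes $x$. The graph of $\tau$ meets the diagonal of $B\times B$ only at $\pi(x)$, and it does so transversally.

We use $\mathbb F_\ell$-coefficients and trivialize Tate twists. For a $K$-torsor $q$, Haar measure gives a map $\int:q_*\mathbb F_\ell\to\mathbb F_\ell$. It commutes with base change and is left inverse to $q^*$.

Take $q=1\times\pi:U\times U\to U\times B$. We claim that the adjoint map $\mathbb F_\ell\to q^!\mathbb F_\ell$ is an isomorphism. Its target is invertible, because both spaces are cohomologically smooth. Moreover, it is non-zero on every non-empty quasi-compact separated étale open. Indeed, such an open comes from a finite level $K_1$, where $\int$ restricts to $[K:K_1]^{-1}$ times the étale trace. A map from $\mathbb F_\ell$ to an invertible complex which is nowhere locally zero is an isomorphism, so the claim holds.

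Now $q$ maps the diagonal $\Delta_U$ isomorphically onto the graph of $\pi$. By the claim, there is a class $c\in H^{2d}_{\Delta_U}(U\times U)$ such that
$$\textstyle\int c=(\pi\times1)^*[\Delta_B]$$
in cohomology with support in that graph.

Pull back along $U\to U\times B$, $u\mapsto(u,\tau\pi(u))$. The torsor $q$ becomes $U\times K$, which maps to $U\times U$ by $(u,k)\mapsto(u,k\tau u)$. We obtain a class $c'$ supported on
$$\{(u,k):k\tau u=u\}=\{(k_1x,\ k_1\tau'k_1^{-1}):k_1\in K\},$$
and it satisfies $\int c'=\pi^*[\pi(x)]$.

This support is profinite. So $c'$ defines an element of $H^{2d}_c(U\times K)$, that is, a locally constant function $K\to H^{2d}_c(U)$. This function vanishes outside the conjugacy class of $\tau'$, which is nowhere dense. It is therefore zero.

Hence $\pi^*[\pi(x)]=0$ in $H^{2d}_c(U)$. Applying $\int$ once more gives $[\pi(x)]=0$ in $H^{2d}_c(B)$. But the class of a point is non-zero, so $x$ is singular. ∎
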